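\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{\textbf{Definition}}[section]
\newtheorem{lemma}[definition]{\textbf{Lemma}}
\newtheorem{proposition}[definition]{\textbf{Proposition}}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem*{conjecture}{\textbf{Conjecture}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\car}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[On Cartan subalgebras for higher rank lattices]{On Cartan subalgebras of crossed products by higher rank lattices}
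\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice, or any Zariski dense discrete subgroup, in a connected semisimple Lie group with finite center and without compact factors. We prove that, for every free ergodic probability measure preserving action $\Gamma\car(X,\mu)$, the factor $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy. This extends the theorem of Popa and Vaes from real rank one to all ranks, and applies to all such actions of $\mathrm{SL}_n(\Z)$. As a consequence, the orbit equivalence rigidity theorems for higher rank lattices hold at the level of von Neumann algebras. More generally, for any trace preserving action $\Gamma\car(B,\tau)$, every regular subalgebra of $B\rtimes\Gamma$ that is amenable relative to $B$ intertwines into $B$.
\end{abstract}

\maketitle

\section{Introduction}

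Throughout the paper, $G$ is a non-trivial connected semisimple real Lie group with finite center and without compact factors, $K<G$ is a maximal compact subgroup, and $P<G$ is a minimal parabolic subgroup. We fix a discrete subgroup $\Gamma<G$ such that $\mathrm{Ad}(\Gamma)$ is Zariski dense in $\mathrm{Ad}(G)$. By Borel's density theorem, every lattice qualifies. The main example is $\mathrm{SL}_n(\Z)<\mathrm{SL}_n(\mathbb R)$ with $n\geq3$.

Connes' rigidity problem asks how much of a higher rank lattice survives in its von Neumann algebras. For group factors of property~(T) lattices in characteristic zero, a solution was recently given in \cite{OA26}. For the factor $L^\infty(X)\rtimes\Gamma$ of a free ergodic probability measure preserving (pmp) action, the pair $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ determines the orbit equivalence relation \cite{FM77}, and this relation is extremely rigid by the work of Zimmer \cite{Zim84} and Furman \cite{Fur99a,Fur99b}. The missing step is to locate $L^\infty(X)$ inside the factor.

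This is a question about normalized subalgebras. A von Neumann subalgebra $A\subset M$ is \emph{regular} if the unitaries of $M$ that normalize $A$ generate $M$. It is a \emph{Cartan subalgebra} if it is also maximal abelian.

When the normalizing unitaries are those of $\Gamma$, boundary theory gives precise answers. Kalantar and Panagopoulos \cite{KP23} showed that the $\Gamma$-invariant subalgebras of $L(\Gamma)$ come from normal subgroups, for irreducible lattices in center-free groups whose simple factors have higher rank. Amrutam and Hartman \cite{AH24}, and then Zhou \cite{Zho26}, obtained classification results of this kind inside the noncommutative Poisson boundary $L^\infty(G/P)\rtimes\Gamma$. The normalizer of an unknown Cartan subalgebra, however, has no a priori relation to $\Gamma$.

The first uniqueness theorem for Cartan subalgebras is due to Ozawa and Popa \cite{OP10}, for profinite actions of free groups. Chifan and Sinclair \cite{CS13} extended it to profinite actions of hyperbolic groups.

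Popa and Vaes \cite{PV14a,PV14b} proved uniqueness for \emph{all} free ergodic pmp actions of non-elementary hyperbolic groups, of lattices in rank one simple Lie groups, and of products of such groups. Their proof uses weak amenability. Lattices in higher rank simple Lie groups are not weakly amenable, and do not even have the approximation property \cite{LdlS11,HdL13}.

For these lattices, uniqueness was obtained within restricted classes of Cartan subalgebras. Ioana \cite{Io11} proved that Bernoulli actions of ICC property~(T) groups have a unique \emph{group measure space} Cartan subalgebra. Boutonnet, Ioana and Peterson \cite{BIP21} proved that every \emph{weakly compact} Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is conjugate to $L^\infty(X)$.

Our main result places no restriction on the action or on the Cartan subalgebra.

\begin{letterthm}\label{thmA}
Let $\Gamma<G$ be as above and let $\Gamma\car(X,\mu)$ be any free ergodic pmp action. Then every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.
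\end{letterthm}

\begin{lettercor}\label{corB}
Assume that $G$ is simple, with trivial center and real rank at least two, and that $\Gamma$ is a lattice. Let $\Gamma\car(X,\mu)$ be a free ergodic pmp action and put $M=L^\infty(X)\rtimes\Gamma$. Suppose that $M\cong(L^\infty(Y)\rtimes\Lambda)^t$ for some $t>0$ and some free ergodic pmp action of an arbitrary countable group $\Lambda$. Then:
\begin{enumerate}
\item the two actions are stably orbit equivalent;
\item there is a homomorphism $\Lambda\to\mathrm{Aut}(G)$ with finite kernel whose image is a lattice;
\item if $X$ has no $\Gamma$-equivariant quotient of the form $G/\Gamma'$ with $\Gamma'<G$ a lattice, then the two actions are virtually isomorphic in the sense of \cite{Fur99b}.
\end{enumerate}
Moreover, the fundamental group of $M$ is trivial.
\end{lettercor}

The hypothesis in (3) holds, for instance, for all profinite actions. Both statements come from the next theorem. It may be viewed as a noncommutative form of the fact that amenable normal subgroups of $\Gamma$ are finite.

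\begin{letterthm}\label{thmC}
Let $\Gamma\car(B,\tau)$ be a trace preserving action on a tracial von Neumann algebra, and put $M=B\rtimes\Gamma$. If a regular von Neumann subalgebra $A\subset M$ is amenable relative to $B$, then $A\prec_MB$.
\end{letterthm}

Here $A$ is \emph{amenable relative to $B$} if $\langle M,e_B\rangle$ has an $A$-central state whose restriction to $M$ is $\tau$. This holds whenever $A$ is amenable \cite[Section 2.2]{OP10}. The symbol $\prec_M$ is Popa's intertwining relation, about which we need the following facts.

\begin{lemma}[{\cite[Corollary 2.3]{Po06b}, \cite[Theorem A.1]{Po06a}}]\label{lem:popa}
Let $A$ and $B$ be von Neumann subalgebras of a tracial von Neumann algebra $M$.
\begin{enumerate}
\item $A\not\prec_MB$ if and only if there is a net of unitaries $a_i\in A$ such that $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in M$.
\item If $M$ is a $\mathrm{II}_1$ factor and $A,B$ are Cartan subalgebras with $A\prec_MB$, then $A$ and $B$ are unitarily conjugate.
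\end{enumerate}
\end{lemma}

To prove Theorem~\ref{thmC}, we study certain random operators on $L^2(M)$, which we call \emph{steps} (Definition~\ref{def:step}). A typical step is $\xi\mapsto t\xi v^*$, where $v$ is a random unitary normalizing $A$ and $t$ is an approximation of $v$ with finite Fourier support. The \emph{defect} of a step measures how far its average is from fixing the vector $1$. Its \emph{rate} is the norm of an associated Markov operator on a second Hilbert space. The proof consists of two opposite estimates.

\begin{letterthm}\label{thmD}
Assume that $A\subset M$ is regular and amenable relative to $B$. For every $\delta\in(0,1)$ there is $\eta>0$ such that every step with defect at most $\eta$ has rate greater than $1-\delta$.
\end{letterthm}

Relative amenability lets us localize vectors of $L^2(M)$ near points of $G/P$, compatibly with right multiplication by $A$. Most translates of a localized vector are almost orthogonal, with a loss that is only polynomial in the length of the translations. This is the principle behind Haagerup's inequality \cite{Ha79}; see also \cite{KS96} for representations realized on a boundary. The difficulty in higher rank is that removing the remaining translates from a Fourier series is not a bounded operation on $M$. We handle this with a random walk on $\Gamma$, which makes the removed part exponentially small in $L^2$. Regularity of $A$ allows us to undo the random walk at an arbitrarily small exponential cost.

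\begin{letterthm}\label{thmE}
Assume that $A\subset M$ is regular and $A\not\prec_MB$. There is $\delta\in(0,1)$ such that, for every $\eta>0$, there is a step with defect at most $\eta$ and rate at most $1-\delta$.
\end{letterthm}

The second Hilbert space is modelled on the one that Popa and Vaes \cite{PV14a,PV14b} use for their relative version of the weak compactness of \cite{OP10}. The proof of Theorem~\ref{thmE} is a quantitative variant of the argument by which \cite{PV14b,BIP21} turn almost invariant vectors into an invariant measure on a boundary. Theorem~\ref{thmD} takes over the role played by weak amenability in \cite{OP10,PV14a,PV14b}.

Theorem~\ref{thmC} concerns amenable subalgebras only. The full analogue of Margulis' normal subgroup theorem would be the following statement, which is not proved here.

\begin{conjecture}
Let $\Gamma$ be a lattice in a simple Lie group with trivial center and real rank at least two. Then every diffuse regular von Neumann subalgebra of $L(\Gamma)$ has finite index.
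\end{conjecture}

\subsection*{AI use statement}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\section{Notation and preliminary estimates}

\subsection{The boundary}
Let $\cX=G/K$, with base point $o$, and let $\ell$ be the real rank of $G$. Put $|g|=d(o,go)$ and $\Gamma_r=\{g\in\Gamma\mid |g|\leq r\}$. The sets $\Gamma_r$ are finite and symmetric. For $S,O\subset\Gamma$ with $S$ finite, define
$$
N(S,O)=\sup_{y\in\Gamma}\#\{h\in S\mid y\in hO\}.
$$
The geometry of $\Gamma$ enters the proof only through the next two lemmas.

\begin{lemma}\label{lem:geometry}
There are a finitely supported symmetric probability measure $\nu$ on $\Gamma$ with $\nu(e)\geq1/2$, constants $c_1,c_2,C,k_0>0$, and subsets $O_k(g),S_k(g)\subset\Gamma$ with the following properties. For all integers $k_0\leq k\leq l\leq2k$:
\begin{enumerate}
\item $\nu^{*l}\{g\mid gy\notin O_k(g)\}\leq e^{-2c_2k}$ for every $y\in\Gamma$;
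\item $\nu^{*l}\{g\mid h\notin S_k(g)\}\leq e^{-2c_2k}$ for every $h\in\Gamma$;
\item $N(S_k(g)\cap\Gamma_r,O_k(g))\leq C(1+r)^\ell e^{c_1k}$ for every $g\in\Gamma$ and $r\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $P$. Let $W\subset\bigwedge^{\dim\mathfrak u}\mathfrak g$ be the $G$-submodule generated by the line $x_0=\bigwedge^{\dim\mathfrak u}\mathfrak u$. It is irreducible. Its highest restricted weight $\chi$ is the sum of the positive restricted roots with multiplicities, and the corresponding weight space is $x_0$. The orbit $Gx_0=Kx_0$ is a copy of $G/P$.

Give $W$ a $K$-invariant Euclidean structure for which the Cartan subspace $\mathfrak a$ acts by symmetric operators. For lines $x,x'$ spanned by unit vectors $w,w'$, put $\|gx\|=\|gw\|$ and $d(x,x')=\min\|w\pm w'\|$. We claim that
\begin{equation}\label{eq:count}
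\sum_{h\in\Gamma_r}\frac1{\|h\|\,\|h^{-1}x\|}\leq C(1+r)^\ell\qquad(x\in Gx_0).
\end{equation}
Let $\nu_P$ be the $K$-invariant probability measure on $Gx_0$. The function $x\mapsto\|g^{-1}x\|^{-1}$ is the Poisson kernel $dg\nu_P/d\nu_P$, so its $\nu_P$-integral is $1$. In Cartan coordinates, the density of the Haar measure at $H\in\mathfrak a^+$ is at most a constant times $e^{\chi(H)}=\|\exp H\|$. By left $K$-invariance,
$$
\int_{|g|\leq r}\frac{dg}{\|g\|\,\|g^{-1}x\|}=\int_{|g|\leq r}\frac{dg}{\|g\|}=O\big((1+r)^\ell\big).
$$
Choose a compact identity neighborhood $U\subset G$ whose left $\Gamma$-translates are disjoint. On each set $hU$ the integrand is comparable to its value at $h$, uniformly in $h$ and $x$. This proves \eqref{eq:count}.

The group $\Gamma$ has a finitely generated Zariski dense subgroup \cite[Theorem 3]{Ti72}. Choose $\nu$ so that its support generates such a subgroup. This subgroup is strongly irreducible on $W$, and it is proximal on $W$ by the theorem of Goldsheid and Margulis; see \cite[Chapter 6]{BQ16}. The large deviation estimates for products of random matrices \cite[Proposition 14.3 and Lemma 14.11]{BQ16} therefore give $c_1,c_2>0$ such that, for all large $l$ and all $x,x'\in\mathbb P(W)$,
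\begin{align}
\nu^{*l}\{g\mid d(gx,gx')>e^{-c_1l}\}&\leq e^{-2c_2l},\label{eq:ld1}\\
\nu^{*l}\{g\mid |\cos\angle(gx,x')|<e^{-c_1l/3}\}&\leq e^{-2c_2l}.\label{eq:ld2}
\end{align}
Define
\begin{align*}
O_k(g)&=\{y\in\Gamma\mid d(yx_0,gx_0)\leq e^{-c_1k}\},\\
S_k(g)&=\{h\in\Gamma\mid \|h(gx_0)\|\geq2e^{-c_1k}\|h\|\}.
\end{align*}
Then (1) follows from \eqref{eq:ld1}. If $x_h$ is a line on which $h$ attains its norm, then $\|hx\|\geq\|h\|\,|\cos\angle(x,x_h)|$ for every line $x$. Since $e^{-c_1l/3}\geq2e^{-c_1k}$ for large $k$, (2) follows from \eqref{eq:ld2}.

Finally, suppose that $h\in S_k(g)$ and $y\in hO_k(g)$. The line $x'=h^{-1}yx_0$ is within $e^{-c_1k}$ of $gx_0$, so $\|hx'\|\geq e^{-c_1k}\|h\|$. As $\|h^{-1}(yx_0)\|=\|hx'\|^{-1}$, the element $h$ contributes at least $e^{-c_1k}$ to the sum in \eqref{eq:count} with $x=yx_0$. This proves (3).
\end{proof}

Let $\overline\cX$ be the visual compactification of $\cX$. Two sequences that tend to infinity at bounded distance from each other have the same limit points in $\overline\cX$. Hence
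\begin{equation}\label{eq:slow}
\lim_{|g|\to\infty}|f(gso)-f(go)|=0\qquad(f\in C(\overline\cX),\ s\in\Gamma).
\end{equation}

\begin{lemma}\label{lem:nomeasure}
There are $\eps_0>0$, a finite set $F\subset\Gamma$ and a finite set $\mathcal F$ of real functions in the unit ball of $C(\overline\cX)$ such that every positive functional $\omega$ on $C(\overline\cX)$ satisfies
$$
\max_{s\in F,\,f\in\mathcal F}|\omega(s\cdot f)-\omega(f)|\geq\eps_0\,\omega(1).
$$
\end{lemma}

\begin{proof}
By compactness, it suffices to show that $\overline\cX$ carries no $\Gamma$-invariant probability measure. There is none on $\cX$, where the infinite group $\Gamma$ acts properly. An invariant measure on $\partial\cX$ would disintegrate over the $G$-orbits, and so give one on $G/Q$ for some proper parabolic subgroup $Q$. Embed $G/Q$ in the projective space of a non-trivial irreducible representation of $\mathrm{Ad}(G)$. Since $\Gamma$ acts strongly irreducibly, Furstenberg's lemma \cite[Lemma 3.2.1]{Zim84} shows that its image is relatively compact. By Zariski density, the image of $G$ is then compact, which is impossible.
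\end{proof}

\subsection{A family of polynomials}

\begin{lemma}\label{lem:poly}
For every $\eps>0$ there are $\theta(\eps)>0$ and polynomials $q_n(t)=\sum_{j=n}^{2n}q_{n,j}t^j$, $n\geq1$, with $\sum_j|q_{n,j}|\leq e^{\eps n}$ and the following property. If $T$ is a positive contraction on a Hilbert space and $\|T\xi-\xi\|\leq\theta(\eps)/10$, then $\|q_n(T)\|\leq1$ and $\|q_n(T)\xi-\xi\|\leq1/10$ for all $n$.
\end{lemma}

\begin{proof}
For $0<\theta<1/2$, take the binomial tail
$$
q_n(t)=\sum_{0\leq i\leq2\theta n}\binom{2n}{i}(1-t)^it^{2n-i}.
$$
Its monomials have degree between $n$ and $2n$. The absolute values of its coefficients have sum at most $\sum_{i\leq2\theta n}\binom{2n}i2^i$, which is at most $e^{\eps n}$ for all $n$ if $\theta$ is small enough. On $[0,1]$ we have $0\leq q_n\leq1$, and $1-q_n(t)\leq(1-t)/\theta$ by Markov's inequality. Now apply the spectral theorem.
\end{proof}

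\subsection{Admissible elements and steps}
From now on, $M=B\rtimes\Gamma$ is as in Theorem~\ref{thmC}, $A\subset M$ is regular, and $\cG$ is the normalizer of $A$ in $\mathcal U(M)$. Let $M_0$ be the linear span of the elements $bu_g$, with $b\in B$ and $g\in\Gamma$. Both $M_0$ and $\operatorname{span}\cG$ are weakly dense $*$-subalgebras of $M$. We use Kaplansky's density theorem for them without further comment.

Put $\cD=B\otimes_{\max}A^{\mathrm{op}}$, and write $a^\circ\in\cD$ for the element corresponding to $a\in A$. The discrete group $\Gamma\times\cG$ acts on $\cD$ by
$$
\alpha_{(g,v)}(ba^\circ)=(u_gbu_g^*)(vav^*)^\circ.
$$
In the algebraic crossed product $\mathfrak B=\cD\rtimes_{\mathrm{alg}}(\Gamma\times\cG)$, we denote the canonical unitaries by $u_g$ and $w_v$. Thus $M_0\subset\mathfrak B$, and $M_0$ commutes with all $a^\circ$ and all $w_v$. The $*$-algebra $\mathfrak B$ acts on $L^2(M)$ by
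$$
t\cdot\xi=t\xi,\qquad a^\circ\cdot\xi=\xi a,\qquad w_v\cdot\xi=\xi v^*\qquad(t\in M_0).
$$

We call $x\in\mathfrak B$ \emph{admissible} if it is a finite convex combination
\begin{equation}\label{eq:admissible}
x=\sum_ip_i\,t_ia_i^\circ w_v,
\end{equation}
where $t_i\in M_0$ and $a_i\in A$ are contractions and $v\in\cG$ does not depend on $i$. It has \emph{length at most $r$} if all $t_i$ have Fourier support in $\Gamma_r$. Admissible elements act as contractions on $L^2(M)$. They are stable under adjoints and products, and length is subadditive.

Expand $x=\sum_hx_hu_hw_v$ with $x_h\in\cD$, and put $x_S=\sum_{h\in S}x_hu_hw_v$ for $S\subset\Gamma$. Since $E_B(t_it_i^*)\leq1$, convexity of the row norm gives
\begin{equation}\label{eq:row}
\sum_hx_hx_h^*\leq1.
\end{equation}
The operators $x_S$ are not contractions in general. However, put $\mathrm{wt}_x(h)=\sum_ip_i\|E_B(t_iu_h^*)\|_2^2$, so that $\sum_h\mathrm{wt}_x(h)\leq1$. For every \emph{contraction} $\zeta\in M$, the triangle inequality in \eqref{eq:admissible} gives
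\begin{equation}\label{eq:bounded}
\|x_S\zeta\|_2^2\leq\sum_{h\in S}\mathrm{wt}_x(h).
\end{equation}

We now define the second Hilbert space. Let $L^2(\cD^{**})$ be the standard form of the bidual of $\cD$. Each positive functional $m$ on $\cD$ is represented by a unique vector $m^{1/2}$ in the positive cone. The canonical unitary $\kappa_\gamma$ implementing $\alpha_\gamma$ satisfies $\kappa_\gamma m^{1/2}=(m\circ\alpha_\gamma^{-1})^{1/2}$. We regard $\Gamma$ and $\cG$ as subgroups of their product. On $\cH=\ell^2(\Gamma,L^2(\cD^{**}))$, define
\begin{align*}
(\lambda(du_s)\Xi)(g)&=d\,\kappa_s\Xi(s^{-1}g),\\
(\lambda'(du_s)\Xi)(g)&=\Xi(gs)\,\alpha_g(d)^*,\\
(\sigma_v\Xi)(g)&=\kappa_v\Xi(g).
\end{align*}
If $\Xi$ is viewed as the formal series $\sum_g\Xi(g)u_g$, then $\lambda(y)\Xi=y\Xi$ and $\lambda'(y)\Xi=\Xi y^*$ for $y\in\cD\rtimes_{\mathrm{alg}}\Gamma$. Thus $\lambda$ and $\lambda'$ are commuting $*$-representations, the second one conjugate linear, and $\sigma_v$ implements $\alpha_v$ in both. By Fell's absorption principle, both are contractive on $M_0$ for the norm of $M$.

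For an admissible element $x=yw_v$, put
$$
\Theta(x)=\lambda(y)\lambda'(y)\sigma_v.
$$
This is a contraction, and $\Theta(xx')=\Theta(x)\Theta(x')$ and $\Theta(x^*)=\Theta(x)^*$. We regard $m^{1/2}$ as a vector of $\cH$ supported at $e$. For positive functionals $m,m'$ on $\cD$, a direct computation gives
\begin{equation}\label{eq:coefficient}
\ip{\Theta(x)m'^{1/2}}{m^{1/2}}=\sum_h\ip{x_h\,(m'_h)^{1/2}}{m^{1/2}x_h},\qquad m'_h=m'\circ\alpha_{(h,v)}^{-1}.
\end{equation}
Every term of this sum is nonnegative.

\begin{definition}\label{def:step}
A \emph{step} is a random admissible element $x$, taking finitely many values, such that $R=\EE x$ acts as a positive operator on $L^2(M)$. Its \emph{defect} is $\|R1-1\|_2$ and its \emph{rate} is $\|\EE\,\Theta(x)\|$.
\end{definition}

The element $v\in\cG$ attached to a step is allowed to be random.

\section{The case where $A$ is amenable relative to $B$}

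In this section we fix an $A$-central state on $\langle M,e_B\rangle$ extending $\tau$. Let $(\cK,\zeta_0)$ be its GNS representation and let $\iota:L^2(M)\to\cK$ be the isometry $y\mapsto y\zeta_0$. By centrality, the formula $a^\circ(T\zeta_0)=Ta\zeta_0$ defines a representation of $A^{\mathrm{op}}$ that commutes with $\langle M,e_B\rangle$. Hence $\cD\rtimes_{\mathrm{alg}}\Gamma$ acts on $\cK$, and $\iota$ and $\iota^*$ intertwine this action with the one on $L^2(M)$.

For $O\subset\Gamma$, let $P_O=\sum_{g\in O}u_ge_Bu_g^*\in\ell^\infty(\Gamma)\subset\langle M,e_B\rangle$. On $\cK$, this projection commutes with $\cD$, and $u_gP_Ou_g^*=P_{gO}$.

\begin{definition}
Let $O\subset\Gamma$ and let $m$ be a positive functional on $\cD$. A vector $\xi\in L^2(M)$ is \emph{$(O,m)$-localized} if, for all finite $S\subset\Gamma$ and all $d_h\in\cD$,
$$
\Big\|\sum_{h\in S}u_hd_h\xi\Big\|_2^2\leq N(S,O)\sum_{h\in S}m(d_h^*d_h).
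$$
\end{definition}

\begin{lemma}\label{lem:localized}
Let $O\subset\Gamma$, $g\in\Gamma$ and $z=\sum_i\beta_iv_i$, where $v_i\in\cG$ and $\sum_i|\beta_i|\leq L$. Then $(\iota^*P_O\iota u_g)z^*$ is $(O,m)$-localized for some $m$ with $m(1)\leq L^2$.
\end{lemma}

\begin{proof}
Put $\zeta=P_O\iota u_g$ and $m_0(d)=\ip{d\zeta}{\zeta}$. The vector $u_hd_h\zeta$ lies in the range of $P_{hO}$, and $\sum_{h\in S}P_{hO}\leq N(S,O)$. So for every unit vector $\zeta'\in\cK$,
$$
\Big|\sum_{h\in S}\ip{u_hd_h\zeta}{\zeta'}\Big|^2
\leq\sum_{h\in S}\|d_h\zeta\|^2\sum_{h\in S}\|P_{hO}\zeta'\|^2
\leq N(S,O)\sum_{h\in S}m_0(d_h^*d_h).
$$
Thus $\xi_0=\iota^*\zeta$ is $(O,m_0)$-localized. Since $u_hd_hw_v=w_vu_h\alpha_v^{-1}(d_h)$, the vector $w_v\xi_0=\xi_0v^*$ is $(O,m_0\circ\alpha_v^{-1})$-localized. By the Cauchy--Schwarz inequality, we can take $m=L\sum_i|\beta_i|\,m_0\circ\alpha_{v_i}^{-1}$.
\end{proof}

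The next lemma is a form of the inequality between the parallel sum and the geometric mean of two positive forms \cite{PW75}. For commutative $\cD$ it amounts to $\min(s,t)\leq\sqrt{st}$.

\begin{lemma}\label{lem:split}
For positive functionals $m,m'$ on $\cD$ and $d\in\cD$,
$$
\inf\{m(yy^*)+m'(z^*z)\mid y,z\in\cD,\ y+z=d\}\leq\ip{d\,m'^{1/2}}{m^{1/2}d}.
$$
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, we may allow $y,z\in\cD^{**}$. Let $p$ and $p'$ be the supports of $m$ and $m'$. The parts $(1-p)d$ and $pd(1-p')$ can be put into $y$ and $z$, respectively, at no cost. They do not affect the right-hand side either. So we may assume that $d\in p\cD^{**}p'$.

Let $\Delta$ be the relative modular operator on $pL^2(\cD^{**})p'$. Its square root is the closure of the map $z\,m'^{1/2}\mapsto m^{1/2}z$, for $z\in p\cD^{**}p'$; see \cite[Chapters VIII and IX]{Tak03}. With $\zeta=d\,m'^{1/2}$, the infimum is at most $\|\Delta^{1/2}(\zeta-\zeta')\|^2+\|\zeta'\|^2$ for every $\zeta'$ in the domain of $\Delta^{1/2}$. For $\zeta'=\Delta(1+\Delta)^{-1}\zeta$, this quantity equals
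$$
\ip{\Delta(1+\Delta)^{-1}\zeta}{\zeta}\leq\ip{\zeta}{\Delta^{1/2}\zeta}=\ip{d\,m'^{1/2}}{m^{1/2}d}.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:twosided}
Let $\xi$ be $(O,m)$-localized and $\xi'$ be $(O',m')$-localized, with $\|\xi\|_2,\|\xi'\|_2\leq1$. For every admissible $x$ and every finite $S\subset\Gamma$,
\begin{align}
\|(x_S)^*\xi\|_2^2&\leq N(S^{-1},O)\sum_{h\in S}m(x_hx_h^*),\label{eq:one}\\
|\ip{x_S\xi'}{\xi}|^2&\leq2\max\{N(S^{-1},O),N(S,O')\}\,\ip{\Theta(x)m'^{1/2}}{m^{1/2}}.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:one} is the definition applied to $(x_S)^*=w_v^*\sum_{h\in S}u_{h^{-1}}x_h^*$.

For \eqref{eq:two}, let $N$ be the maximum in the statement, and write $x_h=y_h+z_h$ in $\cD$. We estimate $\sum_{h\in S}y_hu_hw_v$ by applying its adjoint to $\xi$. We estimate $\sum_{h\in S}z_hu_hw_v=w_v\sum_{h\in S}u_h\alpha_{(h,v)}^{-1}(z_h)$ by applying it to $\xi'$. This gives
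$$
|\ip{x_S\xi'}{\xi}|\leq\Big(N\sum_{h\in S}m(y_hy_h^*)\Big)^{1/2}+\Big(N\sum_{h\in S}m'_h(z_h^*z_h)\Big)^{1/2}.
$$
Square this inequality, optimize each decomposition by Lemma~\ref{lem:split}, and use \eqref{eq:coefficient}.
\end{proof}

We next use the regularity of $A$. Let $\nu$ be the measure from Lemma~\ref{lem:geometry} and let $\eta>0$. For $s\in\operatorname{supp}\nu$, choose contractions $z_s\in\operatorname{span}\cG$ with $z_e=1$, $z_{s^{-1}}=z_s^*$ and $\|z_s-u_s\|_2\leq\eta$. Let $L\geq1$ be such that each $z_s$ is a linear combination of elements of $\cG$ whose coefficients have $\ell^1$-norm at most $L$. We call
$$
T:L^2(M)\to L^2(M),\qquad T\xi=\sum_s\nu(s)\,u_s\xi z_s^*,
$$
a \emph{transfer operator with error $\eta$ and cost $L$}. It is a self-adjoint contraction, and it is positive because $\nu(e)\geq1/2$. Moreover $\|T1-1\|_2\leq\eta$. We have no control on $L$ in terms of $\eta$.

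\begin{proposition}\label{prop:key}
Let $T,T'$ be transfer operators with costs $L,L'$. Let $k_0\leq k\leq k'$, $k\leq l\leq2k$ and $k'\leq l'\leq2k'$ be integers. Let $x$ be a random admissible element of length at most $r$, taking finitely many values, and put $C_r=(C(1+r)^\ell)^{1/2}$. Then
\begin{align*}
|\ip{(\EE x)\,T'^{\,l'}1}{T^l1}|\leq{}&2e^{-c_2k}+2C_rL^{2k}e^{c_1k/2}e^{-c_2k'}\\
&+2C_rL^kL'^{\,k'}e^{c_1k'/2}\,\|\EE\,\Theta(x)\|^{1/2}.
\end{align*}
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_l$ be independent with law $\nu$. Put $g=s_1\cdots s_l$, $z=z_{s_1}\cdots z_{s_l}$, and
$$
\zeta=u_gz^*,\qquad\xi=(\iota^*P_{O_k(g)}\iota u_g)z^*.
$$
Then $\zeta$ is a contraction in $M$, $\EE\zeta=T^l1$, and $\|\xi\|_2\leq1$. By Lemma~\ref{lem:localized}, $\xi$ is $(O_k(g),m)$-localized for a functional $m$ that depends only on $(s_1,\dots,s_l)$ and satisfies $m(1)\leq L^{4k}$. Also,
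\begin{equation}\label{eq:close}
\EE\|\zeta-\xi\|_2^2\leq\ip{\EE(1-P_{g^{-1}O_k(g)})\zeta_0}{\zeta_0}\leq e^{-2c_2k}.
\end{equation}
Indeed, $\EE(1-P_{g^{-1}O_k(g)})\in\ell^\infty(\Gamma)$ is the function of $y$ estimated in Lemma~\ref{lem:geometry}(1).

Define $g',\zeta',\xi',m'$ in the same way from $T',k',l'$. We take the two random paths and $x$ to be independent, so the quantity to be estimated is $|\EE\ip{x\zeta'}{\zeta}|$. Put
$$
S=\{h\in\Gamma_r\mid h^{-1}\in S_k(g)\},\qquad S'=S\cap S_{k'}(g').
$$
By Lemma~\ref{lem:geometry}(3),
\begin{equation}\label{eq:mult}
N(S^{-1},O_k(g))\leq C_r^2e^{c_1k},\qquad N(S',O_{k'}(g'))\leq C_r^2e^{c_1k'}.
\end{equation}
We decompose
\begin{align*}
\ip{x\zeta'}{\zeta}={}&\ip{x_{\Gamma_r\setminus S}\,\zeta'}{\zeta}+\ip{x_S\zeta'}{\zeta-\xi}\\
&+\ip{\zeta'}{(x_{S\setminus S'})^*\xi}+\ip{\zeta'-\xi'}{(x_{S'})^*\xi}+\ip{x_{S'}\xi'}{\xi},
\end{align*}
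and bound the mean absolute value of each of the five terms.

For the first two terms, we use that $\zeta'$ is a contraction. By \eqref{eq:bounded} and Lemma~\ref{lem:geometry}(2), averaging over the first path gives
$$
\EE\|x_{\Gamma_r\setminus S}\,\zeta'\|_2^2\leq\EE\sum_h\mathrm{wt}_x(h)\,\nu^{*l}\{g\mid h^{-1}\notin S_k(g)\}\leq e^{-2c_2k}.
$$
Also $\|x_S\zeta'\|_2\leq1$ by \eqref{eq:bounded}, so \eqref{eq:close} controls the second term. Each of these two terms contributes at most $e^{-c_2k}$.

For the next two terms, we use that $\xi$ is localized. By \eqref{eq:one} and \eqref{eq:mult},
$$
\|(x_{S\setminus S'})^*\xi\|_2^2\leq C_r^2e^{c_1k}\sum_{h\notin S_{k'}(g')}m(x_hx_h^*).
$$
By \eqref{eq:row} and Lemma~\ref{lem:geometry}(2), the average of the right-hand side over the second path is at most $C_r^2e^{c_1k}L^{4k}e^{-2c_2k'}$. Similarly $\|(x_{S'})^*\xi\|_2\leq C_re^{c_1k/2}L^{2k}$, while $\EE\|\zeta'-\xi'\|_2\leq e^{-c_2k'}$ by \eqref{eq:close} for the second path. Each of these two terms contributes at most $C_rL^{2k}e^{c_1k/2}e^{-c_2k'}$.

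For the last term, \eqref{eq:two} and \eqref{eq:mult} give
$$
|\ip{x_{S'}\xi'}{\xi}|^2\leq2C_r^2e^{c_1k'}\ip{\Theta(x)m'^{1/2}}{m^{1/2}}.
$$
The functionals $m$ and $m'$ do not depend on $x$. The average of the right-hand side over $x$ is therefore at most $2C_r^2e^{c_1k'}L^{2k}L'^{\,2k'}\|\EE\,\Theta(x)\|$. Adding the five bounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Fix $\delta\in(0,1)$, and let $\theta(\cdot)$ be as in Lemma~\ref{lem:poly}. We make the following choices, in this order.
\begin{enumerate}
\item Put $\eps=c_2/4$. Choose a transfer operator $T$ with error $\theta(\eps)/10$, and let $L$ be its cost.
\item Choose an integer $p\geq1$ such that $L^2e^{c_1/2}e^{-c_2p}\leq e^{-c_2}$.
\item Put $\eps'=c_2/(4p)$. Choose a transfer operator $T'$ with error $\theta(\eps')/10$, and let $L'$ be its cost.
\item Choose an integer $p'\geq1$ such that $LL'^{\,p}e^{c_1p/2}(1-\delta)^{p'/2}\leq e^{-c_2}$.
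\item Put $\eps''=c_2/(4p')$ and $\eta=\theta(\eps'')/10$.
\end{enumerate}
Suppose that $x$ is a step with defect at most $\eta$ and rate at most $1-\delta$. Put $R=\EE x$, and let $r_0$ bound the length of $x$. Let $q_n,q'_n,q''_n$ be the polynomials from Lemma~\ref{lem:poly} for $\eps,\eps',\eps''$. For an integer $k\geq k_0$, put $k'=pk$, $n=p'k$ and
$$
I_k=\ip{q''_n(R)\,q'_{k'}(T')1}{q_k(T)1}.
$$
Each of the three operators is a contraction that moves $1$ by at most $1/10$. Hence $|I_k|\geq7/10$.

On the other hand, $I_k$ is a linear combination of the numbers $\ip{R^jT'^{\,l'}1}{T^l1}$, with $n\leq j\leq2n$, $k'\leq l'\leq2k'$ and $k\leq l\leq2k$. The coefficients have $\ell^1$-norm at most
$$
e^{\eps k+\eps'k'+\eps''n}=e^{3c_2k/4}.
$$
Let $x^{(j)}$ be the product of $j$ independent copies of $x$. It has length at most $r=2nr_0$ and expectation $R^j$, and
$$
\|\EE\,\Theta(x^{(j)})\|=\|(\EE\,\Theta(x))^j\|\leq(1-\delta)^n.
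$$
By Proposition~\ref{prop:key} and the choices (2) and (4), each of the numbers above has absolute value at most $(2+4C_r)e^{-c_2k}$. Therefore
$$
\frac7{10}\leq\Big(2+4C^{1/2}(1+2p'r_0k)^{\ell/2}\Big)e^{-c_2k/4}.
$$
The right-hand side tends to $0$ as $k\to\infty$, a contradiction.
\end{proof}

\section{The case where $A\not\prec_MB$}

For $\rho\geq0$, let $\Pi_\rho$ be the projection of $\cH$ onto the vectors supported in $\Gamma_\rho$. We first turn the hypothesis $A\not\prec_MB$ into an admissible element that almost fixes $1\in L^2(M)$ but pushes all of $\cH$ far from the origin.

\begin{lemma}\label{lem:far}
Assume that $A\not\prec_MB$. For all $\rho,\eps>0$ there is an admissible element $z$ such that
$$
\|z\cdot1-1\|_2\leq\eps,\qquad\|z^*\cdot1-1\|_2\leq\eps,\qquad\|\Pi_\rho\Theta(z)\|\leq\eps.
$$
\end{lemma}

\begin{proof}
Choose $n$ with $2|\Gamma_\rho|/n\leq\eps^2$. By Lemma~\ref{lem:popa}(1), we can successively choose unitaries $a_1,\dots,a_n\in A$ for which the numbers $\|E_B(a_ia_j^*)\|_2$, $i\neq j$, are as small as we wish. Choose contractions $t_i\in M_0$ very close to $a_i$ in $\|\cdot\|_2$, and put
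$$
p=\bigwedge_{i\neq j}1_{[0,1/n]}\big(|E_B(t_it_j^*)|\big)\in B.
$$
By Chebyshev's inequality, $\tau(1-p)$ is as small as we wish. So we may assume that $\tilde a_i=pt_i$ satisfies $\|\tilde a_i-a_i\|_2\leq\eps$. By construction, $\|E_B(\tilde a_i\tilde a_j^*)\|\leq1/n$ for $i\neq j$.

Put $z=\frac1n\sum_i\tilde a_i(a_i^*)^\circ$. The first two inequalities are clear. Moreover,
$$
\Big\|\sum_hz_hz_h^*\Big\|\leq\frac1{n^2}\sum_{i,j}\|E_B(\tilde a_i\tilde a_j^*)\|\leq\frac2n.
$$
Since $(\lambda(z)\Xi)(g)=\sum_hz_h\kappa_h\Xi(h^{-1}g)$, we get $\|(\lambda(z)\Xi)(g)\|^2\leq\frac2n\|\Xi\|^2$ for each $g\in\Gamma$. Hence $\|\Pi_\rho\Theta(z)\|\leq\|\Pi_\rho\lambda(z)\|\leq\eps$.
\end{proof}

For $f\in C(\overline\cX)$, define an operator on $\cH$ by $(\pi(f)\Xi)(g)=f(go)\Xi(g)$. It commutes with $\lambda'(\cD)$ and with every $\sigma_v$, and $\lambda(u_s)\pi(f)\lambda(u_s)^*=\pi(s\cdot f)$. By \eqref{eq:slow},
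\begin{equation}\label{eq:commutator}
\lim_{\rho\to\infty}\big\|[\lambda'(t)\sigma_v,\pi(f)](1-\Pi_\rho)\big\|=0\qquad(t\in M_0,\ v\in\cG).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmE}]
Take $\eps_0,F,\mathcal F$ from Lemma~\ref{lem:nomeasure}. Choose $\delta\in(0,1)$ such that
\begin{equation}\label{eq:delta}
11\sqrt\delta<\eps_0(1-\delta).
\end{equation}
Let $\eta>0$. The step will be built from three pieces: a truncated random walk on $\cG$, a cutoff $\phi$, and an element $z$ from Lemma~\ref{lem:far}.

\smallskip
\emph{The random walk.} Choose $\eps>0$ with $8|F|\eps^2/\delta\leq(\eta/8)^2$. There are a finite symmetric set $\cV\subset\cG$ and noncommutative polynomials $p_s$, $s\in F$, in variables indexed by $\cV$, such that:
\begin{itemize}
\item $\|u_s-p_s((v)_{v\in\cV})\|_2\leq\eps$;
\item $\|p_s((t_v)_{v\in\cV})\|\leq1$ for every family of contractions with $t_{v^*}=t_v^*$.
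\end{itemize}
To see this, approximate each $u_s$ by an element of $\operatorname{span}\cV$ of norm less than $1$, for a large enough $\cV$. Lift this element, with norm less than $1$, to the universal unital C$^*$-algebra generated by such a family of contractions. Then approximate the lift in norm by a polynomial.

Let $\beta\geq1$ be an upper bound, for all $s\in F$, for the sum of $|\text{coefficient}|\cdot(1+\text{degree})$ over the monomials of $p_s$. Choose an integer $n$ with
\begin{equation}\label{eq:n}
2\beta\,(2|\cV|/n)^{1/2}\leq\sqrt\delta/2.
\end{equation}
Choose contractions $t_v\in M_0$ with $t_{v^*}=t_v^*$ and $\|t_v-v\|_2\leq\min\{\eps/\beta,\eta/(8n)\}$. Let $r_0$ be such that all $t_v$ have Fourier support in $\Gamma_{r_0}$. The remainders
$$
r_s=u_s-p_s((t_v)_{v\in\cV})\in M_0
$$
satisfy $\|r_s\|\leq2$ and $\|r_s\|_2\leq2\eps$.

Let $y$ be the random admissible element that equals $1$ with probability $1/2$, and equals $t_vw_v$ with probability $1/(2|\cV|)$ for each $v\in\cV$. Then $R_0=\EE y$ and $Q=\EE\,\Theta(y)$ are positive contractions on $L^2(M)$ and $\cH$, and $\|R_01-1\|_2\leq\eta/(8n)$.

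\smallskip
\emph{The cutoff.} Put $\mathbf r=\sum_{s\in F}(r_s^*r_s+r_sr_s^*)$, so that $\tau(\mathbf r)\leq8|F|\eps^2$. Choose an integer $j\geq1$ with $\|\mathbf r\|\leq\delta j$, and put
$$
\phi=\Big(1-\frac{\mathbf r}{\delta j}\Big)^j\in M_0.
$$
Then $0\leq\phi\leq1$, $\phi\,\mathbf r\,\phi\leq\delta$ and $1-\phi\leq\mathbf r/\delta$. Hence
\begin{equation}\label{eq:phi}
\|r_s\phi\|\leq\sqrt\delta,\qquad\|r_s^*\phi\|\leq\sqrt\delta,\qquad\|1-\phi\|_2\leq\eta/8.
\end{equation}

\smallskip
\emph{The element $z$.} Put $D_v=\lambda'(t_v)\sigma_v$. It is a contraction that commutes with $\lambda(M_0)$, and $\Theta(t_vw_v)=\lambda(t_v)D_v$. To a monomial $t=t_{v_1}\cdots t_{v_i}$ occurring in some $p_s$, we associate the operator $D=D_{v_1}\cdots D_{v_i}$. By \eqref{eq:commutator}, there is $\rho>0$ such that
\begin{equation}\label{eq:rho}
\|[D,\pi(f)](1-\Pi_\rho)\|\leq\frac{\sqrt\delta}{4\beta}
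\end{equation}
for all these finitely many $D$ and all $f\in\mathcal F$. By Lemma~\ref{lem:far}, choose an admissible $z$ such that $z$ and $z^*$ move $1\in L^2(M)$ by at most $\eta/8$, and
\begin{equation}\label{eq:z}
\|\Pi_{\rho+2nr_0}\Theta(z)\|\leq\frac{\sqrt\delta}{8\beta}.
\end{equation}

\smallskip
\emph{The step.} Let $y_1,\dots,y_{2n}$ be independent copies of $y$, and put
$$
x=\phi\,zz^*\,y_1\cdots y_{2n}\,zz^*\,\phi.
$$
Its expectation $(zz^*\phi)^*R_0^{2n}(zz^*\phi)$ is positive, so $x$ is a step. Its defect is at most
$$
2\cdot\frac\eta8+4\cdot\frac\eta8+2n\cdot\frac\eta{8n}=\eta.
$$
Its rate is $\|Q^n\Theta(zz^*)\Theta(\phi)\|^2$. Suppose that this exceeds $1-\delta$. Then there is a unit vector $\Xi\in\cH$ such that
$$
\Omega=Q^n\Theta(zz^*)\Theta(\phi)\Xi
$$
satisfies $\|\Omega\|^2>1-\delta$. We record three properties of $\Omega$.

First, every positive contraction $T$ satisfies $\|T\zeta-\zeta\|^2\leq\|\zeta\|^2-\|T\zeta\|^2$. Applying this to $\Theta(zz^*)$ and to $Q^n$, we get $\|\Omega-\Theta(\phi)\Xi\|\leq2\sqrt\delta$. Together with \eqref{eq:phi} and $\|r_s\|\leq2$, this gives
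\begin{equation}\label{eq:first}
\|\lambda(r_s)\Omega\|\leq5\sqrt\delta,\qquad\|\lambda(r_s)^*\Omega\|\leq5\sqrt\delta.
\end{equation}

Second, $Q$ changes the distance of the support to the origin by at most $2r_0$. So $\|\Pi_\rho\Omega\|\leq\sqrt\delta/(8\beta)$ by \eqref{eq:z}. Together with \eqref{eq:rho}, this gives
\begin{equation}\label{eq:second}
\|[D,\pi(f)]\Omega\|\leq\frac{\sqrt\delta}{2\beta}.
\end{equation}

Third, $\ip{(1-Q)\Omega}{\Omega}\leq\|Q^{2n}(1-Q)\|\leq1/(2n)$. Hence, for each $v\in\cV$,
$$
\|\Omega\|^2-\operatorname{Re}\ip{\lambda(t_v)D_v\Omega}{\Omega}\leq|\cV|/n.
$$
As $\lambda(t_v)$ and $D_v$ are commuting contractions, both $\|\lambda(t_v)\Omega-D_v^*\Omega\|^2$ and $\|\lambda(t_v)^*\Omega-D_v\Omega\|^2$ are at most $2|\cV|/n$. By iteration, a monomial $t$ of degree $i$ and its associated operator $D$ satisfy
\begin{equation}\label{eq:third}
\|\lambda(t)\Omega-D^*\Omega\|\leq i\,(2|\cV|/n)^{1/2},\qquad\|\lambda(t)^*\Omega-D\Omega\|\leq i\,(2|\cV|/n)^{1/2}.
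\end{equation}

Now fix $s\in F$ and $f\in\mathcal F$, and put $Y=\pi(f)\lambda(u_s)^*$. This is a contraction, and $[D,Y^*]=\lambda(u_s)[D,\pi(f)]$. For a monomial $t$ of $p_s$ of degree $i$, we have
$$
\ip{Y\lambda(t)\Omega}{\Omega}\approx\ip{\Omega}{DY^*\Omega}\approx\ip{Y\Omega}{D\Omega}\approx\ip{\lambda(t)Y\Omega}{\Omega}.
$$
By \eqref{eq:third} and \eqref{eq:second}, the total error is at most $2i(2|\cV|/n)^{1/2}+\sqrt\delta/(2\beta)$. Summing over the monomials and using \eqref{eq:n}, we obtain
$$
|\ip{[Y,\lambda(u_s-r_s)]\Omega}{\Omega}|\leq\sqrt\delta.
$$
By \eqref{eq:first}, it follows that $|\ip{[Y,\lambda(u_s)]\Omega}{\Omega}|\leq11\sqrt\delta$. But $[Y,\lambda(u_s)]=\pi(f)-\pi(s\cdot f)$. So the positive functional $\omega(f)=\ip{\pi(f)\Omega}{\Omega}$ satisfies $\omega(1)>1-\delta$ and
$$
|\omega(s\cdot f)-\omega(f)|\leq11\sqrt\delta\qquad(s\in F,\ f\in\mathcal F).
$$
In view of \eqref{eq:delta}, this contradicts Lemma~\ref{lem:nomeasure}. Hence the rate of $x$ is at most $1-\delta$.
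\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that $A\not\prec_MB$, and let $\delta$ be given by Theorem~\ref{thmE}. Let $\eta$ be given by Theorem~\ref{thmD} for this $\delta$. By Theorem~\ref{thmE}, there is a step with defect at most $\eta$ and rate at most $1-\delta$. This contradicts Theorem~\ref{thmD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Since the action is free and ergodic, $M=L^\infty(X)\rtimes\Gamma$ is a $\mathrm{II}_1$ factor with Cartan subalgebra $B=L^\infty(X)$. Any other Cartan subalgebra $A$ is regular and abelian, hence amenable relative to $B$. Theorem~\ref{thmC} gives $A\prec_MB$, and Lemma~\ref{lem:popa}(2) gives a unitary $u\in M$ with $uAu^*=B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
The amplification of $L^\infty(Y)$ is a Cartan subalgebra of $(L^\infty(Y)\rtimes\Lambda)^t\cong M$. By Theorem~\ref{thmA}, we may compose the isomorphism with an inner automorphism so that it carries this subalgebra onto $L^\infty(X)$. By \cite{FM77}, the orbit equivalence relation of $\Gamma\car X$ is then isomorphic to the $t$-amplification of that of $\Lambda\car Y$. This proves (1).

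In particular, $\Lambda$ is measure equivalent to $\Gamma$, and (2) is the conclusion of Furman's measure equivalence rigidity theorem \cite[Theorem 3.1]{Fur99a}. Statement (3) follows from (1) and his orbit equivalence rigidity theorem \cite[Theorem A]{Fur99b}.

Finally, taking $\Lambda\car Y$ to be $\Gamma\car X$ shows that $M$ and the orbit equivalence relation have the same fundamental group. The latter is trivial for free ergodic pmp actions of such lattices, by a theorem of Gefter and Golodets \cite{GG88}.
\end{proof}

\end{document}
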